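# Optimal Degree-3 Treewidth Sparsifiers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of treewidth $k$ has a topological minor with maximum degree 3, treewidth $\Omega(k/\sqrt{\log k})$ and $O(k^2/\log k)$ vertices. The treewidth is optimal even if the size is unrestricted, and the size is optimal for this treewidth. This proves a conjecture of Chekuri and Chuzhoy in a sharp form. We also show that every graph with $k$ terminals has a minor with at most $k^4$ edges that preserves all vertex connectivities between sets of terminals. Hence treewidth is preserved up to a constant factor by a minor of polynomial size.

## 1. Introduction

### Previous results

Chekuri and Chuzhoy [CC] proved that every graph of treewidth at least $k$ has a topological minor with maximum degree 3, treewidth $\Omega(k/\operatorname{polylog}k)$ and $O(k^4)$ vertices. They find it in randomized polynomial time. The exponent of the logarithm in their proof is at least 144. To my knowledge this is the best result in the literature, and it is still used in work on the excluded grid theorem [Ha].

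They conjectured that such a minor exists with $O(k^2)$ vertices. They also asked two questions:

- Can a minor of size $\operatorname{poly}(k)$ preserve treewidth up to a constant factor?
- Are there small vertex-cut sparsifiers that are minors? The exact sparsifiers of Kratsch and Wahlström [KW] have $O(k^3)$ vertices but are not minors.

The exponent 4 in [CC] comes from a bound on the number of branch vertices needed to route two linkages. Xu and Han [XH] proved a quadratic bound for essentially that problem. Their bound appears to suffice for the conjecture, although I have not seen this recorded. It does not affect the loss in treewidth.

### New results

**Theorem 1.** There are absolute constants $c_0,C_0>0$ with the following property. If $\operatorname{tw}(G)\ge k\ge2$ and $t$ is an integer with $1\le t\le c_0k/\sqrt{\log k}$, then $G$ has a topological minor $H$ of maximum degree 3 with
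$$\operatorname{tw}(H)\ge t\qquad\text{and}\qquad |V(H)|\le C_0t^2 .$$

Both the size and the range of $t$ are optimal up to constants. For the size, every minor of a grid is planar, and a planar graph of treewidth $t$ has $\Omega(t^2)$ vertices. For the range, we have the following.

**Proposition 2.** If $k$ is the treewidth of the hypercube $Q_n$, then every subcubic minor of $Q_n$ has treewidth $O(k/\sqrt{\log k})$.

*Proof.* We have $k=\Theta(2^n/\sqrt n)$ by [CK]. Subcubic minors are topological minors, so it suffices to bound the largest treewidth $p(n)$ of a subcubic subgraph. Such a subgraph has at most $3\cdot2^{n-1}/n$ edges in some coordinate direction. Deleting one end of each leaves disjoint subgraphs of two copies of $Q_{n-1}$. Thus $p(n)\le p(n-1)+3\cdot2^{n-1}/n$, and $p(n)=O(2^n/n)$. ∎

Our main tool answers the two questions above.

**Theorem 3.** Let $T$ be a set of $k$ vertices of $G$. Then $G$ has a minor rooted at $T$, with at most $k^4$ edges, that preserves the maximum number of disjoint $A$–$B$ paths for all $A,B\subseteq T$. Consequently, every graph of treewidth at least $k$ has a minor with $O(k^4)$ edges and treewidth $\Omega(k)$.

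Theorem 1 follows by applying the next three propositions in order, since subcubic minors are topological minors.

**Proposition A.** There is an absolute constant $\Delta_0$ such that every graph of treewidth at least $k\ge 2$ has a minor $H$ of maximum degree at most $\Delta_0$ with $\operatorname{tw}(H)+1=\Omega(k/\sqrt{\log k})$.

**Proposition B.** Every graph $G$ of maximum degree at most $\Delta$ has a subcubic minor $H$ with $\operatorname{tw}(H)+1=\Omega_\Delta(\operatorname{tw}(G))$.

**Proposition C.** There is an absolute constant $C_1$ such that, for $t\ge1$, every subcubic graph of treewidth at least $C_1t$ has a subcubic minor with treewidth at least $t$ and $O(t^2)$ vertices.

Like the conjecture, these are existence results. I do not claim a polynomial-time algorithm.

### Preliminaries

Graphs may have parallel edges, and loops are deleted as they arise. We write $\delta(S)$ for the set of edges leaving $S$, and $d(S)=|\delta(S)|$. The number of vertices of degree at least 3 is $\tau(G)$.

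Let $\kappa_G(A,B)$ be the maximum number of vertex-disjoint $A$–$B$ paths, with one-vertex paths allowed. A *separation* is a pair $(L,R)$ with $L\cup R=V(G)$ such that every edge lies in $L$ or in $R$. Its order is $|L\cap R|$. It is an *$A$–$B$ separation* if $A\subseteq L$ and $B\subseteq R$. By Menger's theorem, the minimum order of an $A$–$B$ separation is $\kappa_G(A,B)$. If $(L,R)$ and $(L',R')$ are separations, then so are $(L\cap L',R\cup R')$ and $(L\cup L',R\cap R')$, with the same total order.

A set $T$ is *node-well-linked* if $\kappa(A,B)=\min(|A|,|B|)$ for all $A,B\subseteq T$. It is *$\alpha$-well-linked* if $d(S)\ge\alpha\min(|T\cap S|,|T\setminus S|)$ for all $S$. We use four standard facts.

**(F1)** The largest node-well-linked set has size $\Theta(\operatorname{tw}(G)+1)$ [Re].

**(F2)** Suppose $G$ has maximum degree at most $\Delta$ and nonnegative vertex weights, none exceeding half the total. Then some set $S$ with between $1/3$ and $2/3$ of the weight has $d(S)\le\Delta(\operatorname{tw}(G)+1)$. To see this, take a bag whose removal leaves components of at most half the weight, and form $S$ from components and vertices of the bag.

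**(F3)** If $T$ is $\alpha$-well-linked in a subcubic graph, then $\kappa(A,B)\ge\min(|A|,|B|)/(1+3/\alpha)$ for $A,B\subseteq T$. Indeed, an $A$–$B$ separation $(L,R)$ of order $s$ satisfies $3s\ge d(L)\ge\alpha(\min(|A|,|B|)-s)$.

**(F4)** A subcubic tree with at least $q$ marked vertices can be partitioned into subtrees with between $q$ and $3q$ marked vertices each. Root it at a leaf, repeatedly cut off a lowest subtree with at least $q$ marks, and merge the remainder with an adjacent piece.

## 2. Small minors preserving all connectivities

Fix a set $T$ of $k$ terminals. A *$T$-minor* is obtained by deleting edges, deleting isolated non-terminals, and contracting edges that do not join two terminals. A vertex formed by contraction keeps the name of its terminal, if it has one. These operations never increase $\kappa(A,B)$ for $A,B\subseteq T$.

A graph is *reduced* if no proper $T$-minor has the same values of $\kappa$ on all pairs of subsets of $T$. A reduced graph has no parallel edges. An edge is *critical for $(A,B)$* if deleting it, or contracting it when this is allowed, lowers $\kappa(A,B)$.

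**Theorem 2.1.** A reduced graph has at most $k^4$ edges. For each $A,B\subseteq T$, at most $2k^2$ of its edges are critical for $(A,B)$.

The proof uses the gammoid method of [KW]. The use of an ordering to lower the exponent is in the spirit of [HLW].

*Proof.* The function $r(X)=\kappa(X,T)$ is the rank function of a gammoid, which is representable over a sufficiently large field [Ma]. We identify each vertex with its representing vector in $\mathbb F^k$.

Let $(L,R)$ and $(U,D)$ be minimum separations for two pairs of subsets of $T$, and put $Q=L\cap U$. We claim that
$$r(Q)=|Q\cap(T\cup R\cup D)|.\tag{1}$$
The separation $(Q,T\cup R\cup D)$ gives the upper bound.

For the lower bound, let $(Z,W)$ be a minimum $Q$–$T$ separation. Then $(Z\cup L,W\cap R)$ separates the pair for which $(L,R)$ is minimum. Hence $(Z\cap L,W\cup R)$ has order at most $r(Q)$. Repeating this with $(U,D)$ shows that $(Q,W\cup R\cup D)$ has order at most $r(Q)$. Since $T\subseteq W$, this proves (1).

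Let $e$ be an edge. Its deletion lowers some $\kappa(A,B)$, so $G-e$ has an $A$–$B$ separation $(L_e,R_e)$ of order $\kappa_G(A,B)-1$. Name the ends of $e$ so that $x_e\in L_e\setminus R_e$ and $y_e\in R_e\setminus L_e$. Then $(L_e+y_e,R_e)$ and $(L_e,R_e+x_e)$ are minimum $A$–$B$ separations of $G$.

There is also a minimum separation $(U_e,D_e)$, for some pair of terminal sets, with $x_e,y_e\in U_e\cap D_e$. If both ends are terminals, take $(V(G),T)$ for the pair $(T,T)$. Otherwise contracting $e$ lowers some connectivity, and we lift a minimum separation of $G/e$ for that pair.

Apply (1) to $(L_e+y_e,R_e)$ and to $(L_e,R_e+x_e)$, each together with $(U_e,D_e)$. Since $x_e\in D_e$, we get
$$r\big((L_e\cap U_e)+y_e\big)=r(L_e\cap U_e)+1 .$$
By this and the three symmetric statements, there are linear functionals

- $\alpha_e,\alpha'_e$, equal to 1 at $y_e$ and vanishing on $L_e\cap U_e$ and $L_e\cap D_e$ respectively;
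- $\beta_e,\beta'_e$, equal to 1 at $x_e$ and vanishing on $R_e\cap U_e$ and $R_e\cap D_e$ respectively.

Every edge $f\ne e$ lies in one of these four sets. So the matrix with entries
$$\alpha_e(y_f)\,\alpha'_e(y_f)\,\beta_e(x_f)\,\beta'_e(x_f)$$
is the identity. It is an entrywise product of four matrices of rank at most $k$, so $|E(G)|\le k^4$.

Now fix $(A,B)$ and write $\kappa=\kappa_G(A,B)$.

*Edges whose deletion lowers $\kappa$.* For each such $e$, choose $(L_e,R_e)$ for this pair with $|L_e|$ minimum. Suppose $f\neq e$ is another such edge and $f$ does not lie in $R_e$. Then $f$ lies in $L_e$. Consider
$$\sigma=(L_e\cap L_f,R_e\cup R_f),\qquad \sigma'=(L_e\cup L_f,R_e\cap R_f),$$
which have total order $2\kappa-2$.

- If $e$ lies in $R_f$, then $\sigma$ is a separation of $G-f$ and $\sigma'$ is one of $G-e$. Both therefore have order $\kappa-1$.
- If $e$ lies in $L_f$, then $\sigma'$ is a separation of $G$, so $\sigma$ has order at most $\kappa-2$. Adding $x_e$ to its right side gives a separation of $G-f$ of order at most $\kappa-1$.

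In both cases minimality gives $L_f\subseteq L_e$. The inclusion is strict because of $y_f$. Hence the matrix $\beta_e(x_f)\beta'_e(x_f)$, ordered by $|L_e|$, is triangular with unit diagonal. So there are at most $k^2$ such edges.

*Edges whose contraction lowers $\kappa$.* Choose $(U_e,D_e)$ for this pair with $|U_e|-|D_e|$ minimum. Suppose another such edge $f$ does not lie in $D_e$. Then it lies in $U_e$, and $(U_e\cap U_f,D_e\cup D_f)$ is a minimum $A$–$B$ separation with $f$ in both sides. By minimality $U_f\subseteq U_e$ and $D_e\subsetneq D_f$. Hence the matrix $\alpha'_e(y_f)\beta'_e(x_f)$, ordered by $|U_e|-|D_e|$, is triangular with unit diagonal. Again there are at most $k^2$ such edges. ∎

Theorem 3 follows. For its second statement, take a node-well-linked set $T$ of size $\Theta(k)$ and use (F1).

**Lemma 2.2.** Let $H$ be a $T$-minor of $G$, and let $A,B\subseteq T$. Then $G$ has a $T$-minor $H'$ such that $\kappa_{H'}\ge\kappa_H$ on all pairs of terminal sets, $\kappa_{H'}(A,B)=\kappa_G(A,B)$, and $|E(H')|\le|E(H)|+3k^2$.

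*Proof.* Among the $T$-minors of $G$ that preserve $\kappa(A,B)$ and have $H$ as a $T$-minor, let $G'$ have the fewest edges. Each edge of $E(G')\setminus E(H)$ is deleted or contracted in passing to $H$. This operation can be performed first, so by minimality it lowers $\kappa(A,B)$.

Let $H'$ be a reduced $T$-minor of $G'$ with the same connectivities as $G'$. For an edge $e$ of $H'$, the graph $H'-e$ is a $T$-minor of $G'-e$, and likewise for contraction when it is allowed. Thus each edge of $E(H')\setminus E(H)$ either joins two terminals or is critical for $(A,B)$ in $H'$. There are at most $k^2+2k^2$ such edges. ∎

**Lemma 2.3.** If $H$ is a $T$-minor of $G$, then $H$ is a $T$-minor of a spanning subgraph $G'$ of $G$ with $\tau(G')\le2|E(H)|$.

*Proof.* Keep the edges of $H$. In the branch set of each vertex $v$, keep a minimal tree containing the ends of these edges and the terminal, if there is one. With the edges of $H$ attached as pendant edges, this tree has at most $\deg_H(v)+1$ leaves. So it has at most $\deg_H(v)$ vertices of degree at least 3. ∎

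## 3. Bounded degree: proof of Proposition A

### 3.1 A fractional solution

The following lemma is the only step that loses more than a constant factor. Its proof follows Feige, Hajiaghayi and Lee [FHL].

**Lemma 3.1.** Let $T$ be node-well-linked with $|T|=k\ge2$. There are rational edge weights $x\ge0$ and $\alpha=\Omega(1/\sqrt{\log k})$ such that $x(\delta(v))\le1$ for all $v$, and $x(\delta(S))\ge\alpha\min(|T\cap S|,|T\setminus S|)$ for all $S$.

*Proof.* Put $w(S)=|T\cap S||T\setminus S|/k$. This lies between half of $\min(|T\cap S|,|T\setminus S|)$ and that minimum. Maximize $a$ subject to $x\geq0$, $x(\delta(v))\le1$ and $x(\delta(S))\ge a\,w(S)$.

By LP duality the optimum equals $\sum_vs_v$, for some $s\ge0$ and some $\ell_1$ pseudometric $\ell$ on $V(G)$ with
$$s_u+s_v\ge\ell(u,v)\ \text{ for each edge }uv,\qquad \sum_{\{u,v\}\subseteq T}\ell(u,v)=k .$$

The Arora–Rao–Vazirani theorem ([ARV]; see [FHL]) states that every $k$-point $\ell_1$ pseudometric has a 1-Lipschitz map $f$ to $\mathbb R$ that preserves an $\Omega(1/\sqrt{\log k})$ fraction of the sum of all distances. Apply it to $T$, and extend $f$ to a 1-Lipschitz map on $V(G)$.

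For each $\theta$, the set $\{v:|f(v)-\theta|\le s_v\}$ meets every edge leaving $\{f\le\theta\}$. It therefore has at least $w(\{f\le\theta\})$ vertices. Integrating over $\theta$,
$$2\sum_vs_v\ge\frac1k\sum_{\{u,v\}\subseteq T}|f(u)-f(v)|=\Omega(1/\sqrt{\log k}).\qquad∎$$

### 3.2 Rounding

The next lemma is a weak form of a theorem of Anari and Oveis Gharan [AO]. The convex program and the geometric view of its dual are theirs. We include a short proof of the form we need.

Fix a vertex $o$ and work in $\mathbb R^{V-o}$, with $\mathbf 1_o=0$. For an edge $e=vw$ put $b_e=\mathbf 1_v-\mathbf 1_w$. "$K$-edge-connected" means that there are at least two vertices and all nontrivial cuts have at least $K$ edges; $K$ need not be an integer.

**Lemma 3.2.** Let $K$ exceed a sufficiently large absolute constant. Let $G$ be $K$-edge-connected with maximum degree at most $10K$. Then there is a positive definite matrix $D$ such that $\mathbf 1_S^{\mathsf T}D\mathbf 1_S\le d(S)$ for all $S\subseteq V-o$, and $\sum_{e\ni v}b_e^{\mathsf T}D^{-1}b_e\le K^{0.9}$ for all $v$.

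*Proof.* Minimize $\rho=\max_v\sum_{e\ni v}b_e^{\mathsf T}D^{-1}b_e$ subject to the cut constraints. This convex program is strictly feasible. Its minimum is attained, because the feasible set is bounded and the objective tends to infinity near singular matrices. Suppose $\rho>K^{0.9}$.

*The dual.* The optimality conditions give multipliers $y_v,\mu_S\ge0$, supported on tight constraints, with $\sum y_v=1$ and
$$\sum_vy_v\sum_{e\ni v}D^{-1}b_eb_e^{\mathsf T}D^{-1}=\sum_S\mu_S\mathbf 1_S\mathbf 1_S^{\mathsf T}.\tag{2}$$
Let $\ell(u,v)=\sum_S\mu_S|\mathbf 1_S(u)-\mathbf 1_S(v)|$. Multiplying (2) by $D$ and taking traces gives $\sum_e\ell(e)=\rho$. Put $r_v=y_v\rho^2/K^2$ and $\Sigma=\sum_vr_v>0$. Then
$$\sum_e\ell(e)\le K^{1.1}\Sigma .\tag{3}$$

For each vertex $u$ define a vector $p_u$, indexed by the incident pairs $(v,e)$ with $e=vw$, by
$$p_u(v,e)=\sqrt{y_v}\,(\mathbf 1_v-\mathbf 1_w)^{\mathsf T}D^{-1}\mathbf 1_u .$$
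By (2), $\|p_u-p_{u'}\|_2^2=\ell(u,u')$. Also, for each $v$,
$$\sum_{e=vw}(p_v-p_w)(v,e)=\sqrt{y_v}\,\rho=K\sqrt{r_v}.\tag{4}$$
Call $v$ *good* if $r_v>0$ and $\sum_{e\ni v}\ell(e)\le4K^{1.1}r_v$. By (3), good vertices contribute at least half of $\Sigma$.

*One scale.* Let $r$ be an integer power of 2 for which the set $W$ of good vertices with $r\le r_v<2r$ is nonempty. For $v\in W$, call a pair $(v,e)$ *short* if $\ell(e)\le\sqrt K\,r$. Each other pair at $v$ contributes at most $\sqrt{\ell(e)}\le\ell(e)/(K^{1/4}\sqrt r)$ to (4), for a total of at most $8K^{0.85}\sqrt r$. So, summed over $W$, the short pairs contribute at least $\frac12K|W|\sqrt r$.

Among the ends of edges in short pairs, take a maximal set $P$ with pairwise $\ell$-distances greater than $10^{-4}r$. Let $\Pi$ be the orthogonal projection onto the span of $\{p_u:u\in P\}$. For a short pair, $\|(I-\Pi)(p_v-p_w)\|_2\le\sqrt r/50$. There are at most $10K|W|$ short pairs, and the squared norms of the rows of $\Pi$ sum to at most $|P|$. By Cauchy–Schwarz,
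$$\tfrac12K|W|\sqrt r\le\tfrac15K|W|\sqrt r+\sqrt{|P|}\,\sqrt{8K^{1.1}r|W|}.$$
Hence $|P|\ge K^{0.9}|W|/100$.

*Summing the scales.* By the Nash-Williams–Tutte theorem, $G$ has $\lfloor K/2\rfloor$ edge-disjoint spanning trees. By (3), one has $\ell$-length at most $3K^{0.1}\Sigma$. Realize $\ell$ in a finite-dimensional $\ell_1$ space, and let $\Gamma$ be the drawing of this tree by straight segments.

Let $h(s)$ be the infimum of the total diameter of a finite cover of $\Gamma$ by sets of diameter at most $s$. Then $h$ is nonincreasing and $0\le h\le3K^{0.1}\Sigma$.

With $r,W,P$ as above, put $s=10^{-4}r/3$ and take a cover by sets of diameter at most $s$. For $u\in P$, the sets meeting the ball $B(u,s)$ have total diameter at least $s$, because $\Gamma$ contains points at every distance in $[0,s]$ from $u$. No set meets two of these balls. All these sets can be replaced by $|W|$ balls of diameter $3\sqrt K\,r$ centred at $W$. Therefore
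$$h(10^{-4}r/3)-h(3\sqrt K\,r)\ \ge\ |P|s-3\sqrt K\,r|W|\ \ge\ K^{0.8}\sum_{v\in W}r_v .$$
The intervals $[10^{-4}r/3,\,3\sqrt K\,r]$ overlap at most $O(\log K)$ times. Summing over $r$ gives $K^{0.8}\Sigma/2\le O(K^{0.1}\log K)\,\Sigma$, a contradiction. ∎

We use the Kadison–Singer theorem of Marcus, Spielman and Srivastava [MSS] in the following form [KLS]: if $\sum u_iu_i^{\mathsf T}\preceq I$ and $\|u_i\|\le\eta$ for all $i$, then there are signs with $\|\sum\pm u_iu_i^{\mathsf T}\|\le4\eta$.

**Lemma 3.3.** There is an absolute constant $\Delta_0$ such that, for $K\ge1$, every $K$-edge-connected graph $G$ of maximum degree at most $5K$ has a spanning subgraph $H$ of maximum degree at most $\Delta_0$ with $d_H(S)\ge d_G(S)/K$ for all $S$.

*Proof.* First consider a graph satisfying the hypotheses of Lemma 3.2, and let $\eta=K^{-1/40}$. Let $F$ be the set of edges with $b_e^{\mathsf T}D^{-1}b_e\le\eta^2$. At each vertex, at most $K^{0.95}$ edges are outside $F$.

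Put $M=D+\sum_eb_eb_e^{\mathsf T}$ and sign the vectors $M^{-1/2}b_e$, $e\in F$, by the theorem above. Since $\mathbf 1_S^{\mathsf T}M\mathbf 1_S\le2d(S)$, the signs in any cut $\delta(S)$ sum to at most $8\eta\,d(S)$ in absolute value. Delete the negative edges. Every cut keeps at least a $\frac12-4\eta$ fraction of its edges, and every vertex keeps at most a $\frac12+5\eta$ fraction of its edges.

Repeat this, with $K_1=K$ and $K_{i+1}=(\frac12-4K_i^{-1/40})K_i$, until $K_i$ is below a large constant $K_*$. Each step multiplies the ratio of the maximum degree to $K_i$ by at most $1+O(K_i^{-1/40})$. The $K_i$ decrease geometrically, so this ratio stays at most 10 if $K_*$ is large. At the end $1\le K_i<K_*$, the degrees are at most $10K_*$, and every cut has kept at least a $K_i/K$ fraction of its edges. ∎

*Proof of Proposition A.* By (F1), after changing $k$ by a constant factor, there is a node-well-linked set $T$ of size $k$. Take $x,\alpha$ from Lemma 3.1. We may assume that $k$ is large, so that $k\ge5/\alpha$. Delete the edges of weight zero and keep the component containing $T$.

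Call $S$ *small* if $|S\cap T|\le k/2$. A small set contains at most $x(\delta(S))/\alpha$ terminals. Partition the vertices into as few parts as possible, each connected, small, and with $x(\delta(\cdot))\le1$. Contract the parts. Call a part *light* if its weighted degree is at most $1/2$, and *heavy* otherwise. No two light parts are adjacent, since they could be merged.

We assign each light part to a heavy neighbour by the rounding of [LST]. In a copy of the bipartite graph between light and heavy parts, shift weights alternately around cycles, preserving weighted degrees, until the support is a forest. Root each tree at a heavy part. Assign each light part to one of its children if it has any, and otherwise to its parent. A heavy part receives leaves of total weighted degree at most 1, and at most one other light part.

Contract each heavy part together with the light parts assigned to it. In the resulting minor, each vertex has weighted degree at most $5/2$ and contains at most $5/(2\alpha)\le k/2$ terminals.

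Every nontrivial cut of this minor has weight more than $1/2$. Indeed, its small side contains a heavy part. The component of that side containing this part is either the part itself or a union of several parts. In the second case its boundary has weight more than 1, by the choice of the partition.

Choose an integer $K$ with $2Kx$ integral, and replace each edge $e$ by $2Kx_e$ parallel edges. Lemma 3.3 gives a subgraph $H$ with maximum degree at most $\Delta_0$ and $d_H(S)\ge2x(\delta(S))$. Weight each vertex by its number of terminals. Then (F2) gives $\Delta_0(\operatorname{tw}(H)+1)\ge2\alpha k/3$. The underlying simple graph of $H$ is the required minor. ∎

## 4. Degree three: proof of Proposition B

Let $h$ be the size of a largest node-well-linked set. We may assume that $h$ is large in terms of $\Delta$. Among minors of maximum degree at most $\Delta$ with a node-well-linked set $T$ of size $h$, choose one minimizing $|V|+|E|$. Call it $G$, and let $n=|V(G)|$. Every non-terminal has degree at least 3.

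### 4.1 Isoperimetry and counting bonds

**Lemma 4.1.** For every $S$, we have $d(S)\ge\frac13\min(|S|,n-|S|)^{1/4}$. In particular, $G$ is connected.

*Proof.* By symmetry assume $|S\cap T|\le h/2$, so that $|S\cap T|\le d(S)$. Let $B$ consist of the vertices of $S$ that are terminals or are incident with $\delta(S)$. Then $|B|\le2d(S)$. By Theorem 2.1 and Lemma 2.3, $G[S]$ has a spanning subgraph $J$ with the same connectivities between subsets of $B$ and with $\tau(J)\le2|B|^4$.

Replacing $G[S]$ by $J$ keeps $T$ node-well-linked. Indeed, let $(L,R)$ be a separation of the new graph. Its restriction to $S$ can be replaced by an $(L\cap B)$–$(R\cap B)$ separation of $G[S]$ of no larger order. This gives an $(L\cap T)$–$(R\cap T)$ separation of $G$ of order at most $|L\cap R|$.

By minimality $J=G[S]$. Hence $|S|\le|B|+2|B|^4\le81\,d(S)^4$. ∎

A *bond* is a cut whose two sides are nonempty and connected. A side is *small* if it has at most $n/2$ vertices.

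We count bonds by a variant of Karger's contraction algorithm [KS]. For related results in percolation theory see [EST], [HST] and the references there. I do not claim this lemma as new.

**Lemma 4.2.** There is a finite function $\theta(N)$, independent of $G$ and tending to 0 as $N\to\infty$, with the following property. Partition $V(G)$ into connected *cells* of at least $N$ vertices each. Among the bonds of size $j$ that split no cell:

1. at most $2e^{\theta(N)j}$ contain a given edge;
2. at most $162j^4e^{\theta(N)j}$ have a given vertex on a small side.

*Proof.* For (1), we may assume that the edge joins two different cells. Start with the cells as clusters, and call the two clusters containing the ends of the edge *roots*. Repeatedly take a smallest non-root cluster, called *active*, and merge it with a neighbour along a uniformly random edge leaving it. If the active cluster has more than $n/2$ vertices, it is the last non-root, and we instead merge it with a random root. The process ends with a bipartition.

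Fix a bond $\Pi$ counted in (1), and suppose it splits no current cluster. Let the active cluster have $b$ boundary edges, of which $a$ are in $\Pi$. Its side of $\Pi$ is connected and contains a root, so $a\le b-1$. Put $\varphi(b)=(\ln b)/(b-1)$, with $\varphi(1)=1$; this function decreases on $(0,\infty)$. By concavity of the logarithm, the step avoids $\Pi$ with probability $1-a/b\ge e^{-a\varphi(b)}$.

The successive active clusters containing a given vertex have sizes at least $N,2N,4N,\dots$. By Lemma 4.1, the process therefore outputs $\Pi$ with probability at least $\frac12e^{-\theta(N)j}$, where
$$\theta(N)=2\sum_{i\ge0}\varphi\big(\tfrac13(2^iN)^{1/4}\big).$$
Different bonds give disjoint events, which proves (1).

For (2), a small side has at most $81j^4$ vertices. Fix a subtree with $\min(n,81j^4+1)$ vertices containing the given vertex. Each bond in question contains one of its edges, so (1) applies. ∎

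### 4.2 A random subcubic tree

If $U$ is connected and $u\in U$, there is a *halving path* from $u$: a path in $U$ whose removal leaves components of size at most $|U|/2$. This is the Gyárfás path argument. While a larger component remains, it is adjacent to the last vertex of the path, and we extend the path into it.

Let $M$ be a large constant depending on $\Delta$. Start with $F$ a halving path of $G$ and with $Z=\emptyset$. While $G-V(F)$ has an unfrozen component $U$ with $|U|>M$, do the following.

- If more than half the edges of $\delta(U)$ have an end in $Z$, *freeze* $U$.
- Otherwise choose a uniformly random edge $vu\in\delta(U)$ with $u\in U$ and $v\notin Z$. Add this edge and a halving path of $U$ from $u$ to $F$, and add $v$ to $Z$.

At the end $F$ is a subcubic tree whose vertices of degree 3 all lie in $Z$. Every component of $G-V(F)$ has at most $n/2$ vertices, and either is frozen or has at most $M$ vertices. The boundaries of these components are pairwise disjoint bonds.

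Put $\varepsilon=40\Delta M^{-1/4}$. We claim that
$$\Pr[W\subseteq Z]\le\varepsilon^{|W|}\quad\text{for every vertex set }W.\tag{5}$$
Given the past, a step on $U$ chooses $v$ with some probability $p_v$. By Lemma 4.1, $p_v$ is at most $6|U|^{-1/4}$ times the number of edges from $v$ to $U$. The processed components containing a fixed neighbour of $v$ at least halve in size each time, and all have more than $M$ vertices. So in every run the values $p_v$ sum to at most $\varepsilon$.

Let $a_v\ge0$ be $\varepsilon$ minus the sum of these values so far. Then $\prod_{v\in W\setminus Z}a_v$ is a supermartingale: with all indices in $W\setminus Z$, its expectation after a step is at most
$$\prod_v(a_v-p_v)+\sum_vp_v\prod_{w\ne v}(a_w-p_w)\le\prod_va_v .$$
It starts at $\varepsilon^{|W|}$ and ends at 1 if $W\subseteq Z$. This proves (5).

Call an edge *blocked* if it has an end in $Z$ or leaves a frozen component. Fix a set $Y$ of $m\ge1$ edges. By (5) and a union bound over subsets of their ends, the probability that at least $m/4$ of them have an end in $Z$ is at most $\eta^m$, where $\eta=4\varepsilon^{1/(4\Delta)}$.

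Suppose instead that at least $m/4$ edges of $Y$ leave frozen components. Then there are a subset $Y'\subseteq Y$ and disjoint bonds $\Pi_e\ni e$, $e\in Y'$, of total size at least $m/4$, at least half of whose edges have an end in $Z$. The probability of this is at most
$$\eta^{m/8}\sum_{Y'\subseteq Y}\ \prod_{e\in Y'}\ \sum_{\Pi\ni e}\eta^{|\Pi|/2}\ \le\ 2^m\eta^{m/8}.$$
Here the innermost sum is at most 1 for large $M$, by Lemma 4.2(1) with $N=1$.

Thus at least half of $Y$ is blocked with probability at most $\zeta^m$, where $\zeta\to0$ as $M\to\infty$. Call a bond *blocked* if at least half its edges are blocked. Fix $M$ so large that $\sum_{j\ge1}162j^4e^{\theta(1)j}\zeta^j\le1/4$.

By Lemma 4.2(2), we can fix an outcome and a set $T_1\subseteq T$ with $|T_1|\ge3h/4$, no vertex of which is on a small side of a blocked bond. In particular, $T_1$ avoids the frozen components.

### 4.3 Adding links

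As in [CC], we now contract pieces of a fixed subgraph and sample connections between them.

Let $N$ be a constant, large in terms of $\Delta$ and $M$. Since $|T_1|\le(1+\Delta M)|V(F)|$ and $h$ is large, $F$ has at least $N$ vertices. By (F4), partition $F$ into subtrees with between $N$ and $3N$ vertices each. For each component of $G-V(F)$, choose a neighbour in $F$, outside $Z$ if possible, and add the component to the subtree of that neighbour. This gives connected cells of size at least $N$.

For each unblocked edge $e$ between different cells we define a path $P_e$, its *link*.

- If both ends of $e$ are in $F$, then $P_e=e$.
- Otherwise $e=vu$, with $v\in V(F)\setminus Z$ and $u$ in an unfrozen component $U$. The chosen neighbour $v'$ of $U$ is then outside $Z$. Let $P_e$ run from $v$ along $e$ and through $U$ to $v'$.

A link has at most $M+2$ vertices. So it meets at most $Q$ other links, where $Q$ depends only on $\Delta$ and $M$. Mark each link independently with probability $1/2$. *Keep* $e$ if $P_e$ is marked and meets no other marked link. This happens with probability at least $2^{-Q-1}$.

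Let $\Pi$ be an unblocked bond of size $j$ that splits no cell. At least $j/2$ of its edges have links. Among these we can greedily select $j/(2(Q+1)^2)$ edges whose fates depend on disjoint sets of marks. By Chernoff's bound there is $\gamma>0$, **independent of $N$**, such that $\Pi$ has fewer than $\gamma j$ kept edges with probability at most $e^{-\gamma j}$.

By Lemma 4.1, $j\ge N^{1/4}/3$. Fix $N$ so large that
$$\sum_{j\ge N^{1/4}/3}162j^4e^{(\theta(N)-\gamma)j}\le\tfrac13 .$$
By Lemma 4.2(2), there are an outcome and a set $T_2\subseteq T_1$ with $|T_2|\ge h/2$ satisfying the following:

$(*)$ every bond that splits no cell and has a vertex of $T_2$ on a small side has at least a $\gamma$ fraction of its edges kept.

Let $H$ be the union of $F$ and the links of the kept edges. These links are disjoint and end outside $Z$, so $H$ is subcubic. Let $H^*$ be the graph whose vertices are the cells and whose edges are the kept edges. It is a minor of $H$ with maximum degree at most $3N$.

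Let $S$ be a union of cells, and put $m=\min(|T_2\cap S|,|T_2\setminus S|)$. The cut $\delta_G(S)$ is a disjoint union of bonds, none of which splits a cell. There are $m$ disjoint paths from $T_2\cap S$ to $T_2\setminus S$. Each crosses one of these bonds an odd number of times. That bond separates two vertices of $T_2$, so $(*)$ applies to it. The bonds arising in this way have total size at least $m$. Hence $d_{H^*}(S)\ge\gamma m$.

Finally, each cell contains at most $3N(1+\Delta M)\le|T_2|/2$ vertices of $T_2$. By (F2), $3N(\operatorname{tw}(H^*)+1)\ge\gamma h/6$. With (F1), this proves Proposition B. ∎

## 5. Quadratic size: proof of Proposition C

A *network* is a subcubic graph $G$ with a set $T$ of pairwise nonadjacent terminals of degree one. Put $V^\circ=V(G)\setminus T$. For $A\subseteq T$, let
$$\lambda_G(A)=\min\{d(S):S\cap T=A\}.$$
Edge-disjoint paths between terminals are vertex-disjoint here, so $\lambda_G(A)=\kappa_G(A,T\setminus A)$.

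**Theorem 5.1.** Let $c=10^{-6}$. There is an absolute constant $C$ such that every network with $k$ terminals has a spanning subgraph $H$, containing all terminal edges, with $\tau(H)\le Ck^2$ and $\lambda_H\ge c\,\lambda_G$.

Either the network splits into pieces whose size bounds add up correctly, or it contains many disjoint well-linked pieces. In the second case we sparsify these by induction, restore their well-linkedness by grouping terminals, and connect them using Lemma 2.2. This keeps the loss $c$ from compounding. Well-linked decomposition and grouping are standard techniques; see [CKS, Ch].

*Proof.* Put $q=5/c$ and $\varepsilon=1/(3000q^2)$. The constant $C$ is chosen last. We use induction on $|V^\circ|+|E(G[V^\circ])|$.

Theorem 2.1 and Lemma 2.3 give a subgraph with $\lambda_H=\lambda_G$ and $\tau(H)\le2k^4+k$, including all terminal edges. So we may assume $k\ge3\varepsilon^{-5}$.

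**Step 1: reductions.** If deleting an edge inside $V^\circ$ leaves $\lambda$ unchanged, we apply induction. So assume that each such edge lies in a minimum cut for some $A\subseteq T$.

Define the *cost* of a partition $\{W_i\}$ to be $\sum d(W_i)^2$. Suppose $V^\circ$ has a partition into at least two parts of cost at most $k^2$. Make each $W_i$ a network, with one pendant terminal for each edge of $\delta(W_i)$. Apply induction to each and take the union of the resulting subgraphs.

The values of $\tau$ add. Also $\lambda_H\ge c\lambda_G$. To see this, subdivide the edges between parts. Once the sides of the terminals and subdividing vertices are fixed, the minimum cut is the sum of the minimum cuts in the parts, both in $G$ and in $H$.

We may therefore assume:
$$\text{every partition of }V^\circ\text{ into at least two parts has cost greater than }k^2.\tag{6}$$

For $W\subseteq V^\circ$, let $\nu_W(S)$ count the edges of $\delta(W)$ whose end in $W$ belongs to $S$. Call $W$ *solid* if, for every partition $(W_1,W_2)$ of $W$, at least $\frac15\min_i\nu_W(W_i)$ edges join $W_1$ to $W_2$.

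For $0\le a\le b$ we have $(6a/5)^{3/2}+(b+a/5)^{3/2}\le(a+b)^{3/2}$. So repeatedly splitting non-solid sets partitions any $W$ into solid sets $W_i$ with
$$\sum d(W_i)^{3/2}\le d(W)^{3/2}.\tag{7}$$
This partition has cost at most $d(W)^2$. By (6), $V^\circ$ is solid, and hence $T$ is $\frac15$-well-linked.

**Step 2: if $R\subseteq W\subseteq V^\circ$ and $R$ is solid, then $d(R)\le25\,d(W)$.**

Put $b=d(R)$, $w=d(W)$ and $\nu=\nu_R$, and suppose $b>25w$. Every set $S$ satisfies $\min(\nu(S),b-\nu(S))\le5d(S)$. Call $S$ *big* if $\nu(S)>b/2$.

Choose a big set $Y\subseteq W$ with $d(Y)$ minimum, and subject to this with $|Y|$ minimum. Then $d(Y)\le w$ and $\nu(Y)\ge b-5w>20w$. In particular $\nu(Y)>d(Y)$, so some edge lies inside $Y$. By Step 1 this edge is in a minimum cut $\delta(S)$ for some set of terminals.

Since $d(S\setminus Y)\ge d(S)$, at most $w$ edges of $\delta(S)$ lie inside $Y$. So $Y\cap S$ and $Y\setminus S$ each have at most $2w$ boundary edges. One of them has $\nu>10w$ and is therefore big. Complementing $S$ if necessary, assume it is $Y\cap S$. Submodularity and $d(Y\cup S)\ge d(S)$ give $d(Y\cap S)\le d(Y)$. This contradicts the choice of $Y$.

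**Step 3: many routers.** Put $\beta=\varepsilon^4k$. A *router* is an inclusion-minimal solid set $R$ with $d(R)\ge\beta$. By (7), a set $W$ containing no router has a partition of cost at most $\sqrt\beta\,d(W)^{3/2}$. By first splitting off one vertex, a router $R$ has a partition of cost at most
$$9+\sqrt\beta\,(d(R)+3)^{3/2}\le4\sqrt\beta\,d(R)^{3/2}.$$

Let $\mathcal R$ be a maximal family of disjoint routers. Form a flow network from $G$, with unit capacities, by merging $T$ into a source $s$ and contracting each $R\in\mathcal R$. Attach a leaf $z_R$ to each contracted router by an edge of capacity $\lceil\varepsilon d(R)\rceil$. For $\mathcal I\subseteq\mathcal R$, let $f(\mathcal I)$ be the maximum flow from $s$ to $\{z_R:R\in\mathcal I\}$.

We claim that $f(\mathcal R)\ge k/2$. Otherwise there is $U\subseteq V^\circ$, splitting no member of $\mathcal R$, with
$$d(U)+\varepsilon\sum_{R\in\mathcal R,\ R\not\subseteq U}d(R)<k/2 .$$
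Let $W$ be the part of $V^\circ$ outside $U$ and outside all members of $\mathcal R$. It contains no router, and $d(W)\le k/\varepsilon$. Take $U$ as one part, and partition $W$ and the routers outside $U$ as above. The total cost is at most
$$k^2/4+5\sqrt\beta\,(k/\varepsilon)^{3/2}=(\tfrac14+5\sqrt\varepsilon)k^2<k^2.$$
The one-part partition has cost $k^2$, so this contradicts (6).

**Step 4: boundedly many routers suffice.** Let $\mathcal F$ consist of the families $\{R:z_R\in Y\}$, where $Y$ avoids $s$ and has cut capacity less than $k/4$.

By Step 2, any set that avoids $s$ and contains some $z_R$ has cut capacity at least $\min(\varepsilon\beta,\beta/25)=\varepsilon^5k$. Suppose $\mathcal F$ shatters $2^j$ routers. Then some $j$ of the sets $Y$ place the corresponding leaves in distinct regions of their Venn diagram. All but one of these regions avoid $s$, and their cut capacities sum to at most $jk/2$. Thus $(2^j-1)\varepsilon^5\le j/2$. So the VC-dimension of $\mathcal F$ is bounded in terms of $\varepsilon$.

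Give each router probability proportional to the flow its leaf receives in a maximum flow. By Step 3, each member of $\mathcal F$ has measure less than $1/2$. The net theorem of Haussler and Welzl [HW] states that, in a set system of bounded VC-dimension, boundedly many points meet all sets of measure greater than $1/2$. Apply it to the complements of the members of $\mathcal F$.

We get $\mathcal I\subseteq\mathcal R$, of size at most a constant $m=m(\varepsilon)$, contained in no member of $\mathcal F$. By the max-flow min-cut theorem, $f(\mathcal I)\ge k/4$.

Fix an integral maximum flow to $\mathcal I$. Let $f_R$ be the amount reaching $z_R$, and drop from $\mathcal I$ the routers with $f_R=0$. Using Step 2 with $W=V^\circ$,
$$k/4\le\sum_{R\in\mathcal I}f_R\le k,\qquad f_R\le2\varepsilon d(R)\le50\varepsilon k .\tag{8}$$
In particular $|\mathcal I|\ge2$, so each $R\in\mathcal I$ is a proper subset of $V^\circ$.

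**Step 5: sparsifying the routers.** For $R\in\mathcal I$, choose a set $B_R$ of $3qf_R$ vertices of $R$ incident with $\delta(R)$. This is possible because $9qf_R\le d(R)$. Apply induction to $G[R]$ with a pendant terminal at each vertex of $B_R$, and then remove these terminals. Since $R$ is solid, we get $H_R\subseteq G[R]$ in which $B_R$ is $\frac1q$-well-linked. By (8),
$$\sum_{R\in\mathcal I}\tau(H_R)\le9q^2C\sum f_R^2\le450q^2\varepsilon\,Ck^2=0.15\,Ck^2 .\tag{9}$$

The set $B_R$ lies in one component of $H_R$. By (F4), this component contains $f_R$ disjoint trees with at least $q$ vertices of $B_R$ each. Let $X_R$ consist of one vertex of $B_R$ from each tree.

Then $X_R$ is $\frac12$-well-linked in $H_R$. Indeed, suppose a cut with $y$ edges has at least $a$ vertices of $X_R$ on each side. It splits at most $y$ of the trees, so it has at least $q(a-y)$ vertices of $B_R$ on each side. Hence $y\ge a-y$.

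Put $X=\bigcup X_R$ and $T^*=T\cup X$, so that $k/4\le|X|\le k$. We claim that $T^*$ is $\frac1{21}$-well-linked in $G$.

Let $S$ satisfy $|S\cap T|\le k/2$, so that $|S\cap T|\le5d(S)$. Move each $R\in\mathcal R$ entirely to the side with the larger value of $\nu_R$, obtaining a set $S'$. By solidity, at most $5d(S)$ ends of boundary edges of routers move. So $d(S')\le6d(S)$, and at most $5d(S)$ vertices of $X$ move. The flow gives
$$|S'\cap X|=\sum_{R\in\mathcal I,\ R\subseteq S'}f_R\le d(S')+|S\cap T|\le11d(S).$$
Thus $|S\cap T^*|\le21d(S)$, as claimed. By (F3),
$$\kappa_G(A,B)\ge\min(|A|,|B|)/64\qquad\text{for all }A,B\subseteq T^*.\tag{10}$$

**Step 6: assembly.** By (10), the gammoid on $T$ with rank function $r(A)=\kappa_G(A,X)$ satisfies $|A|\le256\,r(A)$ for all $A$. By Edmonds' matroid partition theorem [Ed], $T$ can therefore be partitioned into $T_1,\dots,T_{256}$ with $\kappa_G(T_i,X)=|T_i|$.

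Start with the spanning subgraph of $G$ whose edges are those of the graphs $H_R$. Outside $T^*$, repeatedly delete vertices of degree at most one and suppress vertices of degree two. This preserves the connectivities of this subgraph on $T^*$. It gives a $T^*$-minor with at most $\frac32(\sum\tau(H_R)+2k)$ edges. Now apply Lemma 2.2 successively to:

- (a) every pair $(X',X\setminus X')$, where $X'$ is a union of sets $X_R$;
- (b) every pair $(T_i,X)$.

Each application adds at most $12k^2$ edges. Convert the result to a subgraph by Lemma 2.3, and add all terminal edges, to obtain $H$. By (9),
$$\tau(H)\le0.45\,Ck^2+7k+24(2^m+256)k^2\le Ck^2$$
for large enough $C$, since $m$ does not depend on $C$.

It remains to bound cuts. Let $S$ be any set and $y=d_H(S)$. Connectivities on $T^*$ in $H$ are at least those in the disjoint union of the $H_R$. So (F3) gives
$$\sum_{R\in\mathcal I}\min(|X_R\cap S|,|X_R\setminus S|)\le7\kappa_H(X\cap S,X\setminus S)\le7y .$$
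Hence some union $X'$ of sets $X_R$ differs from $X\cap S$ in at most $7y$ vertices, and $\kappa_H(X',X\setminus X')\le8y$. By (a) and (10), $\min(|X'|,|X\setminus X'|)\le512y$.

Complementing $S$ if necessary, we get $|X\cap S|\le519y$. By (b), $|T_i\cap S|\le520y$ for each $i$, so $|T\cap S|\le y/c$. Therefore
$$\lambda_H(A)\ge c\min(|A|,|T\setminus A|)\ge c\,\lambda_G(A)$$
for all $A\subseteq T$. ∎

*Proof of Proposition C.* Put $p=\lceil18(t+4)/c\rceil$. By (F1), if $C_1$ is large then $G$ has a node-well-linked set $X$ of size $p$. For each $v\in X$, subdivide an edge next to $v$ and attach a pendant terminal to the new vertex. A cut with $y$ edges separates at most $y$ terminals from their vertices in $X$. So the terminals are $\frac12$-well-linked.

Theorem 5.1 gives a subgraph $H$ with $\tau(H)\le Cp^2$ in which the terminals are $\frac c2$-well-linked. By (F2), $3(\operatorname{tw}(H)+1)\ge cp/6$, so $\operatorname{tw}(H)\ge t+3$.

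Repeatedly delete vertices of degree at most one, suppress vertices of degree two, and remove parallel copies of edges, beginning with the added vertices. These operations preserve treewidth when it is at least 3. The result is a cubic minor of $G$ with treewidth at least $t$ and at most $Cp^2=O(t^2)$ vertices. ∎

This completes the proof of Theorem 1.

## References

- [AO] N. Anari and S. Oveis Gharan. Effective-resistance-reducing flows, spectrally thin trees, and asymmetric TSP. FOCS 2015; arXiv:1411.4613.
- [ARV] S. Arora, S. Rao and U. Vazirani. Expander flows, geometric embeddings and graph partitioning. *J. ACM* 56 (2009).
- [CC] C. Chekuri and J. Chuzhoy. Degree-3 treewidth sparsifiers. SODA 2015; arXiv:1410.1016.
- [Ch] J. Chuzhoy. On vertex sparsifiers with Steiner nodes. STOC 2012.
- [CK] L. S. Chandran and T. Kavitha. The treewidth and pathwidth of hypercubes. *Discrete Math.* 306 (2006).
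- [CKS] C. Chekuri, S. Khanna and F. B. Shepherd. Multicommodity flow, well-linked terminals, and routing problems. STOC 2005.
- [Ed] J. Edmonds. Minimum partition of a matroid into independent subsets. *J. Res. Nat. Bur. Standards* 69B (1965).
- [EST] P. Easo, F. Severo and V. Tassion. Counting minimal cutsets and $p_c<1$. *Forum Math. Pi* (2025).
- [FHL] U. Feige, M. Hajiaghayi and J. R. Lee. Improved approximation algorithms for minimum weight vertex separators. *SIAM J. Comput.* 38 (2008).
- [Ha] M. Hajiaghayi. A polynomial-time sixth-power excluded grid theorem. arXiv:2611.16755.
- [HLW] Z. He, J. Li and M. Wahlström. Near-linear-time, optimal vertex cut sparsifiers in directed acyclic graphs. ESA 2021.
- [HST] I. Hartarsky, F. Severo and A. Teixeira. Weighted isoperimetry implies percolation. arXiv:2609.07768.
- [HW] D. Haussler and E. Welzl. ε-nets and simplex range queries. *Discrete Comput. Geom.* 2 (1987).
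- [KLS] R. Kyng, K. Luh and Z. Song. Four deviations suffice for rank 1 matrices. *Adv. Math.* 375 (2020).
- [KS] D. R. Karger and C. Stein. A new approach to the minimum cut problem. *J. ACM* 43 (1996).
- [KW] S. Kratsch and M. Wahlström. Representative sets and irrelevant vertices: new tools for kernelization. FOCS 2012.
- [LST] J. K. Lenstra, D. B. Shmoys and É. Tardos. Approximation algorithms for scheduling unrelated parallel machines. *Math. Programming* 46 (1990).
- [Ma] J. H. Mason. On a class of matroids arising from paths in graphs. *Proc. London Math. Soc.* 25 (1972).
- [MSS] A. Marcus, D. Spielman and N. Srivastava. Interlacing families II: mixed characteristic polynomials and the Kadison–Singer problem. *Ann. of Math.* 182 (2015).
- [Re] B. Reed. Tree width and tangles: a new connectivity measure and some applications. *Surveys in Combinatorics*, 1997.
- [XH] E. L. Xu and G. Han. The minimum number of hubs in networks. arXiv:1308.2865.
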